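\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\li}[1]{{{}^{#1}\Sigma}}
\newcommand{\ri}[1]{\Sigma^{#1}}
\newcommand{\blw}{\mathrm{W}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\sv}{\mathrm{sv}}

\title{$L^p$-improving estimates for smooth Radon-like operators and the sharp Kakeya-Brascamp-Lieb inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gressman proved a continuum Kakeya-Brascamp-Lieb inequality for families of $k$-dimensional algebraic varieties in $\R^n$, and deduced that a nonconcentration condition implies an $L^r \to L^q$ estimate of restricted strong type on the critical line $q = rn/(n-k)$. This paper strengthens both results. The Kakeya-Brascamp-Lieb inequality is proved with the constant $(n!^k d^n/k!^n)^{1/(n-k)}$ for varieties of degree $d$, and this is the smallest constant valid for all orders of multilinearity. The algebraic hypothesis is then removed from the $L^p$-improving theorem, at every point of the critical line beyond the endpoint, for smooth incidence relations without critical subspaces. When $n$ and $k$ are coprime, this last condition is automatic. An example shows that the endpoint itself can fail for smooth relations.
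\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and statement of results}

Guth's endpoint multilinear Kakeya theorem \cite{guth} was extended to varieties and to Brascamp-Lieb weights by Zhang \cite{zhang} and Zorin-Kranich \cite{zk}. Gressman \cite{g1} derived a continuum form of their inequality and used it to bound Radon-like operators of any dimension and codimension. He later obtained a necessary and sufficient testing condition for strong type bounds on the critical line \cite{g2}. These results rest on the polynomial method. Their constants are unspecified, and they require algebraic submanifolds. Polynomial approximation reaches smooth operators only with a loss which moves the exponents off the critical line \cite{g3}, and the theorem of Tao and Wright on smooth curves \cite{tw} also omits that line. This paper addresses both the constant and the algebraic hypothesis.

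The setting is that of \cite{g1}, except that the two ambient dimensions may differ. Let $1 \leq k < n$, let $\Omega \subset \R^n \times \R^{n'}$ be open, and let $\rho : \Omega \to \R^{n-k}$ be smooth, with $D_x\rho$ and $D_y \rho$ of full rank on the incidence relation $\Sigma := \{\rho = 0\}$. Write $\li{x}$ and $\ri{y}$ for the slices of $\Sigma$ with $x$ or $y$ fixed. For a matrix $\pi$ with $n-k$ rows, put $J(\pi) := \det(\pi\pi^T)^{1/2}$. Define
\[ Tf(x) := \int_{\li{x}} f \, d\sigma, \qquad d\sigma := \frac{d\mathcal H^{n'-n+k}}{J(D_y\rho)}. \]
The relation is left-algebraic of degree $d$ if each $\ri{y}$ lies in an algebraic subset of $\C^n$ of pure dimension $k$ and degree at most $d$. Given $m$, let $p := n/(m(n-k))$, and let $\blw(\{\pi_j\}_{j=1}^m)$ be the reciprocal of the best constant in the inequality
$\int_{\R^n} \prod_j f_j(\pi_j x)^p dx \leq C \prod_j (\int f_j)^p$.

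Theorem 1 of \cite{g1} states that a left-algebraic relation satisfies
\begin{equation} \int_{\R^n} \Big[ \int_{(\li{x})^m} \blw(\{D_x\rho(x,y_j)\}_{j=1}^m)^{\frac1p} \prod_{j=1}^m f_j(y_j) \, d\sigma(y_j) \Big]^p dx \leq C \prod_{j=1}^m \Big( \int f_j \Big)^p \label{kbl} \end{equation}
for some $C = C(n,m,d)$. Theorem 2 of \cite{g1} states that if, in addition,
\begin{equation} \sup_{y_1,\ldots,y_m \in F} \blw(\{D_x\rho(x,y_j)\}_{j=1}^m)^{\frac1p} \gtrsim \sigma(F)^s \label{noncon} \end{equation}
for all $x$ and all Borel $F \subset \li{x}$, then $T$ is of restricted strong type $(r,\frac{rn}{n-k})$ for $r = 1 + s/m$.

The first result here is a stronger form of \eqref{kbl} with its best constant. For a compact convex set $K \subset \R^n$, let $|P_V K|$ be the volume of its orthogonal projection onto a subspace $V$. Define
\[ \|\pi\|_K := J(\pi) \, |P_{\ker \pi} K|, \qquad \Q f(x) := \inf_{|K| = 1} \int_{\li{x}} \|D_x\rho(x,y)\|_K \, f(y) \, d\sigma(y). \]

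\begin{theorem}\label{sharpthm}
Let $c_{n,k} := (n!)^{k/n}/k!$. If $\Sigma$ is left-algebraic of degree $d$, then every Borel function $f \geq 0$ satisfies
\begin{equation} \| \Q f \|_{L^{n/(n-k)}(\R^n)} \leq c_{n,k} \, d \int f, \label{qineq} \end{equation}
and \eqref{kbl} holds for every $m$ with $C = (c_{n,k} d)^{n/(n-k)}$. For all $n,k,d$, and already when $n'=n$, the constant in \eqref{qineq} is best possible, and no smaller $C$ serves in \eqref{kbl} for all $m$. In the multilinear Kakeya case $k=d=1$, $m=n$, the best constant in \eqref{kbl} lies between $e^{-1}(n!)^{1/(n-1)}$ and $(n!)^{1/(n-1)}$.
\end{theorem}

This is a continuum counterpart of the sharp joints theorems of Yu and Zhao \cite{yz} and Chao and Yu \cite{cy}, in which the same factorials and the same extremal hyperplane arrangements occur. The proof uses Yau's solution of the Calabi conjecture in place of the polynomial method.

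By H\"older's inequality, \eqref{qineq} gives an explicit form of the sufficient condition in \cite{g2}. For a weight $w \geq 0$ on $\Sigma$, the $L^r \to L^{rn/(n-k)}$ norm of $f \mapsto \int_{\li{x}} f w \, d\sigma$ is at most
\[ (c_{n,k} d)^{1/r} \sup_{x, \ |K|=1} \Big( \int_{\li{x}} w^{r'} \|D_x\rho\|_K^{1-r'} d\sigma \Big)^{1/r'}. \]
For the dual $k$-plane transform with $r' = n+1$, the supremum is attained at a ball, by a theorem of Milman and Yehudayoff \cite{my}. The bound is then $[(n!\,\omega_n)^k/(k!\,\omega_k)^n]^{1/(n+1)}$, where $\omega_j$ is the volume of the unit ball in $\R^j$. This is the exact norm found by Drouot \cite{drouot}.

The second result concerns smooth relations. By Lemma \ref{bllemma} below, \eqref{noncon} implies the sublevel estimate
\begin{equation} \sigma(\{ y \in \li{x} : J(D_x\rho(x,y) A) \leq \lambda \}) \lesssim \lambda^{1/a} \label{sublevel} \end{equation}
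with $a = s/m$, uniformly in $x$, in $\lambda > 0$, and in matrices $A$ with $|\det A| = 1$. By analogy with simple Brascamp-Lieb data \cite{bcct}, call $\Sigma$ \emph{simple} at $(x,y)$ if, for each subspace $V \subset \R^n$ of dimension $0<j<n$, the minors of $D_x\rho(x,\cdot)|_V$ of order
\[ i_j := \lfloor j(n-k)/n \rfloor + 1 \]
do not all vanish to infinite order at $y$, as functions on $\li{x}$.

\begin{theorem}\label{smooththm}
Let $\Sigma$ be any smooth incidence relation which satisfies \eqref{sublevel} for some $a>0$, and let $(x_0,y_0) \in \Sigma$. Suppose that $\gcd(n,k) = 1$ or, more generally, that $\Sigma$ is simple at $(x_0,y_0)$. After $\Omega$ is replaced by a small neighborhood of $(x_0,y_0)$,
\[ \|Tf\|_{L^{rn/(n-k)}(\R^n)} \leq C_r \|f\|_{L^r(\R^{n'})} \quad \text{for all } 1 + a < r < \infty. \]
In particular, under \eqref{noncon} this holds for all $r > 1 + s/m$.
\end{theorem}

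The coprime case includes curves, hypersurfaces, and every $k$ when $n$ is prime. The necessity results of \cite{g2} apply to smooth relations. They show that the exponent $rn/(n-k)$ cannot be increased, and that boundedness at $r$ forces \eqref{sublevel} locally with $a = r-1$. Theorem \ref{smooththm} therefore determines the local range of boundedness on the critical line up to a single point. That point can be lost.

\begin{theorem}\label{counterthm}
For $(n,n',k) = (2,4,1)$, and also for $(n,n',k) = (8,8,4)$, there is a $C^\infty$ incidence relation through the origin which satisfies \eqref{noncon} with $m=2$ and $s=4$, but for which $T$ is not of restricted weak type $(3,6)$ on any neighborhood of the origin.
\end{theorem}

The first example satisfies the hypotheses of Theorem \ref{smooththm}. The second satisfies every hypothesis of Theorem 2 of \cite{g1} except algebraicity.

Two questions are not settled here. One is the exact constant in \eqref{kbl} for an individual $m$. The other is whether simplicity can be dropped from Theorem \ref{smooththm} when $\gcd(n,k) > 1$. Without it, the argument gives only $r > 1 + 2a$.

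\subsection{Outline and notation}

Section \ref{sharpsec} proves Theorem \ref{sharpthm}. Section \ref{smoothsec} proves Theorem \ref{smooththm}. Its main step shows that a nearly extremal set splits into essentially independent pieces, each lying in a cube whose volume is not much greater than that of the set. Polynomial approximation costs little on such cubes. Section \ref{countersec} proves Theorem \ref{counterthm}, and Section \ref{appendix} is an appendix containing an $L^2$ smoothing estimate.

The notation $A \lesssim B$ means $A \leq CB$, and $A \approx B$ means $A \lesssim B \lesssim A$. In Section \ref{smoothsec} and the Appendix, the constants $C, c > 0$ may depend on $\Sigma$ and $a$. The $i$-th largest singular value of a matrix is denoted $\sv_i$. For a positive definite matrix $M$, $\det(M|_V)$ is the determinant of its quadratic form in an orthonormal basis of $V$.

Two identities will be used repeatedly. With $d\sigma^y := d\mathcal H^k/J(D_x\rho)$ on $\ri{y}$, the coarea formula gives
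\begin{equation} \int_{\R^n} \int_{\li{x}} G \, d\sigma \, dx = \int_{\R^{n'}} \int_{\ri{y}} G \, d\sigma^y dy. \label{fubini} \end{equation}
For $\pi$ surjective and $A := (\det M)^{1/(2n)} M^{-1/2}$, Jacobi's identity for complementary minors gives
\begin{equation} J(\pi A)^2 = J(\pi)^2 \, \frac{\det(M|_{\ker\pi})}{(\det M)^{k/n}}. \label{jacobi} \end{equation}
By \eqref{jacobi} and John's ellipsoid theorem, for each $K$ with $|K|=1$ there is an $A$ with $\det A = 1$ such that $\|\pi\|_K \approx J(\pi A)$ for all $\pi$, with constants depending only on $n$.

\section{Sharp Kakeya-Brascamp-Lieb: Proof of Theorem \ref{sharpthm}}
\label{sharpsec}

\subsection{A sharp visibility lemma}

The following lemma replaces Guth's visibility lemma, in the form given to it in Lemma 1 of \cite{g2}.

\begin{lemma}\label{vislemma}
Let $\psi \geq 0$ be continuous and compactly supported on $\R^n$, with $\int \psi < 1$. There are compact convex sets $K_x$, upper semicontinuous in $x \in \R^n$, such that $n! \, |K_x| \geq \psi(x)$ for all $x$ and
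\[ k! \int_S |P_{T_x S} K_x| \, d\mathcal H^k(x) \leq \deg Z \]
whenever $S \subset \R^n$ is a smooth $k$-dimensional submanifold contained in an algebraic set $Z \subset \C^n$ of pure dimension $k$.
\end{lemma}

The use of Yau's theorem to concentrate Monge-Amp\`ere mass goes back to Demailly \cite{dem93}. Monge-Amp\`ere densities on $\R^n$ have been expressed as volumes of convex bodies in the theory of extremal functions; see \cite{bt86,blmr}.

Normalize $dd^c := \frac{i}{\pi}\partial\bar\partial$, so that the Fubini-Study form $\omega := \frac12 dd^c \log(1+|z|^2)$ satisfies $\int_Z \omega^k = \deg Z$. For a smooth function $U$ of $z = x+iv \in \C^j$, let $LU := (4\partial_{z_a}\partial_{\bar z_b} U)_{a,b}$. Then
\begin{equation} (dd^c U)^j = \frac{j!}{(2\pi)^j} \det LU \, dx \, dv, \qquad \operatorname{Re} LU = D_x^2 U + D_v^2 U. \label{ma} \end{equation}
The proof uses the following standard facts; see \cite{yau} for the first and \cite{dembook} for the others.
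\begin{enumerate}
\item Each smooth positive volume form of mass $1$ on $\C\mathbb P^n$ equals $(\omega + dd^c \phi)^n$ for a smooth $\phi$ with $\omega + dd^c\phi > 0$ and $\max\phi = 0$.
\item The functions $\phi$ with $\omega + dd^c \phi \geq 0$ and $\max \phi = 0$ are bounded in $L^1$.
\item (Chern-Levine-Nirenberg) If $U,U'$ are plurisubharmonic, $U'$ is bounded, and $D \Subset D'$, then $\int_D |U| (dd^c U')^n \leq C_{D,D'} \|U\|_{L^1(D')} \|U'\|_{L^\infty(D')}^n$.
\item (Bedford-Taylor) If continuous plurisubharmonic functions converge locally uniformly, their Monge-Amp\`ere measures converge weakly.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{vislemma}]
\emph{Construction of a potential.} Choose $b_0 > 0$ and a nonnegative $\psi_1 \in C_c^\infty$ with $\int \psi_1 < 1$ such that $\psi_1(x-b) \geq \psi(x)$ whenever $|b| \leq b_0$. Let $\eta$ and $\chi$ be smooth probability densities on $\R^n$, supported in the balls of radii $b_0$ and $1$. For $\epsilon > 0$, apply fact 1 to the volume form
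\[ \psi_1(x) \epsilon^{-n} \chi(v/\epsilon) \, dx\,dv + \Big(1 - \int\psi_1\Big) \omega^n, \]
and call the solution $\phi_\epsilon$. Put
\[ V_\epsilon := \tfrac12\log(1+|z|^2) + \phi_\epsilon, \qquad U_\epsilon(z) := \int_{\R^n} V_\epsilon(z-b)\eta(b)\,db. \]
Translations extend to automorphisms of $\C\mathbb P^n$. Hence $dd^c U_\epsilon$ extends to a K\"ahler form cohomologous to $\omega$, and $\int_Z (dd^c U_\epsilon)^k = \deg Z$. Since $\det^{1/n}$ is concave on positive Hermitian matrices,
\begin{equation} \det \operatorname{Re} LU_\epsilon \geq \det LU_\epsilon \geq \frac{(2\pi)^n}{n!} \psi(x) \epsilon^{-n}\chi(v/\epsilon). \label{detlower} \end{equation}

Apply fact 3 with $U' = \sum_j |\operatorname{Im} z_j - v_j|$, whose Monge-Amp\`ere measure is a fixed multiple of Lebesgue measure on $\R^n + iv$. Together with fact 2, this gives $\int_{|x| \leq R} |V_\epsilon(x+iv)| \, dx \leq C_R$ for $|v| \leq R$. Thus $U_\epsilon$ and all of its $x$-derivatives are locally bounded, uniformly in $\epsilon$. By \eqref{ma}, $D_v^2 U_\epsilon \geq -D_x^2 U_\epsilon$. The $U_\epsilon$ are therefore locally uniformly semiconvex in $v$, and so locally uniformly Lipschitz. Along a sequence $\epsilon \to 0$ they converge locally uniformly to a locally Lipschitz plurisubharmonic function $U$. By interpolation the $x$-derivatives converge in the same sense, so $\nabla_x U$ is continuous. By fact 4, the measure $\mu := (dd^c U|_{Z_{\mathrm{reg}}})^k$ has mass at most $\deg Z$.

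\emph{The sets $K_x$.} Fix $x$, and let $C$ bound $\|D_x^2 U_\epsilon\|$ near $\{x+iv : |v| \leq 1\}$. On the unit ball, the strictly convex functions $f_\epsilon(v) := U_\epsilon(x+iv) + C|v|^2/2$ converge uniformly to a convex function $f$. Define $2\pi K_x$ to be the subdifferential of $f$ at $0$. Its support function is $\lim_{\tau \to 0^+} (U(x+i\tau v) - U(x))/\tau$, so it does not depend on $C$.

Limits of subgradients are subgradients. This shows that $K_x$ is upper semicontinuous in $x$, and that $\nabla f_\epsilon(\{|v| \leq \epsilon\})$ eventually lies in any given neighborhood of $2\pi K_x$. Since $D^2 f_\epsilon \geq \operatorname{Re} LU_\epsilon$, this image has volume at least $(2\pi)^n\psi(x)/n!$ by \eqref{detlower}. Therefore $n! \, |K_x| \geq \psi(x)$.

\emph{The bound on $S$.} The real points of the singular locus of $Z$ are $\mathcal H^k$-null. Near any other point of $S$, the set $Z$ is a holomorphic graph over the complexified tangent space of $S$. This gives a holomorphic chart $g$ of $Z$ whose restriction to $\R^k$ parametrizes $S$. Let $w_0$ be real, and put $x := g(w_0)$ and $\Lambda := Dg(w_0)$. As $\tau \to 0^+$,
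\[ \frac{U(g(w_0 + \tau w)) - U(x)}{\tau} \longrightarrow \nabla_x U(x) \cdot \Lambda \operatorname{Re} w + 2\pi \max_{\xi \in \Lambda^T K_x} \xi \cdot \operatorname{Im} w \]
locally uniformly on $\C^k$, because $U$ is locally Lipschitz and $\nabla_x U$ is continuous. The first term of the limit is pluriharmonic. The second is a convex function of $\operatorname{Im} w$ whose real Monge-Amp\`ere measure is the point mass $(2\pi)^k|\Lambda^T K_x|$ at the origin. By \eqref{ma} and smoothing, the complex Monge-Amp\`ere measure of the limit is $k!\,|\Lambda^T K_x|$ times Lebesgue measure on $\R^k$. Fact 4 now gives
\[ \liminf_{\tau \to 0^+} \frac{g^*\mu(\{|\operatorname{Re} w - w_0| < \tau, \ |\operatorname{Im} w| < \tau\})}{\omega_k \tau^k} \geq k! \, |\Lambda^T K_x|. \]
Restrict $g^*\mu$ to $\{|\operatorname{Im} w| < \tau_0\}$ and project it to $\R^k$. By the Lebesgue differentiation theorem, the resulting measure dominates $k! \, |Dg(w)^T K_{g(w)}| \, dw$. Letting $\tau_0 \to 0$ shows that $\mu|_S \geq k! \, |P_{T_x S} K_x| \, d\mathcal H^k$, which proves the lemma.
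\end{proof}

\subsection{The Brascamp-Lieb weight and projections of convex bodies}

\begin{lemma}\label{bllemma}
Let $\pi_1,\ldots,\pi_m : \R^n \to \R^{n-k}$ be surjective, and let $\blw$ be their weight. If $|\det A| = 1$ and $|K| = 1$, then
\[ \blw^{1/p} \leq \prod_{j=1}^m J(\pi_j A) \qquad \text{and} \qquad \blw^{1/p} \leq \prod_{j=1}^m \|\pi_j\|_K. \]
\end{lemma}
\begin{proof}
Assume $\blw > 0$. The first inequality is essentially contained in Lemma 1 of \cite{g1}. To prove it, put $B_j := \pi_j A A^T \pi_j^T$ and $N := p\sum_j \pi_j^T B_j^{-1} \pi_j$. Testing on Gaussians with covariances $B_j$ gives $\blw \leq (\det N)^{1/2} \prod_j (\det B_j)^{p/2}$. Since $\operatorname{tr}(A^T N A) = n$, one has $\det N \leq 1$, as required.

Let $\iota_j : \R^k \to \ker\pi_j$ be isometries, and put $w := \blw^{1/p}/\prod_j J(\pi_j)$ and $\tilde p := n/(mk)$. By the first inequality and \eqref{jacobi},
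\begin{equation} w^2 (\det M)^{1/\tilde p} \leq \prod_j \det(\iota_j^T M \iota_j) \quad \text{for all } M > 0. \label{dualbl} \end{equation}
Given positive definite $k \times k$ matrices $C_j$, put $N' := \tilde p \sum_j \iota_j C_j \iota_j^T$ and $M := (N' + \epsilon I)^{-1}$. Then $\sum_j \operatorname{tr}(C_j \iota_j^T M \iota_j) \leq n/\tilde p = mk$, so the AM-GM inequality gives $\prod_j \det C_j \det(\iota_j^T M \iota_j) \leq 1$. Using \eqref{dualbl} and letting $\epsilon \to 0$ yields
$\prod_j (\det C_j)^{\tilde p} \leq w^{-2\tilde p} \det N'$.
This says that
\[ \int_{\R^n} \prod_j g_j(\iota_j^T x)^{\tilde p} dx \leq w^{-\tilde p} \prod_j \Big( \int g_j \Big)^{\tilde p} \]
for centered Gaussians $g_j$. By Lieb's theorem \cite{lieb}, it holds for all $g_j \geq 0$. Taking $g_j$ to be the indicator function of $\iota_j^T K$ gives $w \leq \prod_j |P_{\ker\pi_j} K|$.
\end{proof}

\subsection{Deduction of the inequalities}

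The infimum defining $\Q f$ may be restricted to a countable dense family of bodies, so $\Q f$ is measurable. Let $\psi$ and $K_x$ be as in Lemma \ref{vislemma}. By homogeneity in $K$, by \eqref{fubini}, and by the lemma,
\begin{align*} \int \Big(\frac{\psi}{n!}\Big)^{k/n} \Q f \, dx & \leq \int \! \int_{\li{x}} \|D_x\rho\|_{K_x} f \, d\sigma \, dx \\
& = \int f(y) \int_{\ri{y}} |P_{T_x\ri{y}} K_x| \, d\mathcal H^k(x) \, dy \leq \frac{d}{k!} \int f. \end{align*}
Here $\psi^{k/n}$ is an arbitrary nonnegative continuous function of compact support whose $L^{n/k}$ norm is less than $1$. Thus \eqref{qineq} follows by duality.

For \eqref{kbl}, normalize $\int f_j = 1$ and put $f := \frac1m\sum_j f_j$. By Lemma \ref{bllemma} and the AM-GM inequality, the expression in brackets in \eqref{kbl} is at most $(\int \|D_x\rho\|_K f \, d\sigma)^m$ whenever $|K|=1$, and hence is at most $(\Q f(x))^m$. Since $mp = n/(n-k)$, \eqref{qineq} gives \eqref{kbl} with the stated constant.

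\subsection{Optimality of the constant}

Take affine functions $\ell_1,\ldots,\ell_N$ on $\R^n$ such that any $n$ have independent gradients and no $n+1$ have a common zero. For each set $I$ of $n-k$ indices, let $\ell_I := (\ell_i)_{i \in I}$ and let $Q_I \subset \R^k$ be an open unit cube, these cubes being disjoint. For small $\delta>0$ put $O := (0,\delta/d) \times (0,\delta)^{n-k-1}$. Write $y = (t,u) \in \R^k \times \R^{n-k}$. For each $I$ and each $l = 0,\ldots,d-1$, define
\[ \rho(x,y) := \ell_I(x) - \tfrac{l\delta}{d} e_1 - u \quad \text{on} \quad \{ t \in Q_I, \ u \in O, \ \ell_I(x) - \tfrac{l\delta}{d}e_1 \in O \}. \]
These open sets are disjoint, and $\Omega$ is their union. Each nonempty $\ri{y}$ consists of $d$ parallel $k$-planes, and $d\sigma = dt$. Let every $f_j$ be the indicator function of $\bigcup_I Q_I \times O$, so that $\int f_j = \binom{N}{n-k}\delta^{n-k}/d$.

For a set $H$ of $n$ indices, the parallelepiped $\{\ell_H(x) \in (0,\delta)^n\}$ has volume $\delta^n/|\det D\ell_H|$. These parallelepipeds are disjoint when $\delta$ is small. For almost every $x$ in one of them and each $I \subset H$, the slice $\li{x}$ has a piece of measure $1$ on which $D_x\rho = D\ell_I$.

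Call a tuple $(I_1,\ldots,I_m)$ of such subsets balanced if each element of $H$ lies in exactly $1/p$ of them, and let $P_m$ be the proportion of balanced tuples. For a balanced tuple, Finner's inequality \cite{finner} and a change of variables give $\blw(\{D\ell_{I_j}\}_{j=1}^m) \geq |\det D\ell_H|$. So the left-hand side of \eqref{kbl} is at least $\binom Nn \delta^n \binom nk^{mp} P_m^p$. Letting $N \to \infty$ shows that any admissible constant satisfies
\[ C \geq \frac{P_m^p}{n!} \Big[ \binom nk (n-k)! \, d \Big]^{n/(n-k)} = P_m^p \, (c_{n,k} d)^{n/(n-k)}. \]

If $m$ is a multiple of $b := \binom nk$, the tuples which use each subset equally often are balanced. They account for the largest of at most $(m+1)^b$ multinomial terms, so $P_m \geq (m+1)^{-b}$ and $P_m^p \to 1$. This proves optimality for \eqref{kbl}, and therefore also for \eqref{qineq}. When $k=1$ and $m=n$, one has $P_m = n!/n^n \geq e^{1-n}$ and $p = 1/(n-1)$. This completes the proof of Theorem \ref{sharpthm}. \qed

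\section{Smooth Radon-like operators: Proof of Theorem \ref{smooththm}}
\label{smoothsec}

\subsection{Reductions and consequences of simplicity}

Near $(x_0,y_0)$, after permuting coordinates, write $y = (t,u)$ and $\Sigma = \{u = \varphi(x,t)\}$, where $x = (x',x'') \in \R^k \times \R^{n-k}$ and $\partial\varphi/\partial x''$ is invertible. Replacing $\rho$ by $\varphi(x,t) - u$ changes $\sigma$ and $J(D_x\rho \, A)$ by bounded factors and preserves simplicity. It therefore suffices to consider
\[ Tf(x) = \chi_B(x) \int_U f(t,\varphi(x,t)) \, dt, \]
where $B$ and $U$ are small cubes centered at $x_0$ and $t_0$, with $|U| \leq 1/2$. For fixed $x$, write $\pi_t := D_x\varphi(x,t)$.

\begin{proposition}
If \eqref{sublevel} holds and $\gcd(n,k)=1$, then $\Sigma$ is simple at $(x_0,y_0)$.
\end{proposition}
\begin{proof}
Let $\dim V = j$ with $0<j<n$. Coprimality gives $i_j - 1 \leq j(n-k)/n - 1/n$. For $z \geq 1$ put $A := z^{-j/n}(zP_V + P_{V^\perp})$. If $\sv_{i_j}(\pi_t|_V) \leq 1/z$, then $z^{j/n}\pi_t A$ is a bounded perturbation of a matrix of rank at most $i_j - 1$ and norm $O(z)$, so $J(\pi_t A) \lesssim z^{-1/n}$. By \eqref{sublevel}, the set of such $t$ has measure $O(z^{-1/(na)})$. This is impossible if all minors of order $i_j$ vanish to infinite order at $t_0$.
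\end{proof}

Assume simplicity from now on. The Grassmannians are compact. So, after shrinking $B$ and $U$, for every $V$ some minor of order $i_j$ has a $t$-derivative of bounded order which is bounded away from zero on $B \times U$, uniformly in $V$. The standard sublevel estimate for functions of finite type then gives
\begin{equation} |\{ t \in U : \sv_{i_j}(\pi_t|_V) \leq \delta \}| \lesssim \delta^c \qquad (x \in B, \ 0 < \dim V = j < n). \label{svest} \end{equation}

For $R_*$ small and $B$ smaller still, the part in $B$ of the level set of $\varphi(\cdot,t)$ through $x$ lies in a graph $\{x + (w,\gamma(x,t,w)) : |w| \leq R_*\}$. Here $\gamma$ is smooth, $\gamma(x,t,0) = 0$, and $d\sigma^y \approx dw$. The function
\[ G(x,t,R,w) := R^{-1}\gamma(x,t,Rw) \]
is smooth up to $R = 0$, where it equals $\Gamma(x,t)w$ for the matrix $\Gamma$ whose graph is $\ker\pi_t$. Apply simplicity to the line spanned by $(w,\Gamma(x_0,t_0)w)$, with $w \neq 0$. It shows that $(\Gamma(x_0,t) - \Gamma(x_0,t_0))w$ vanishes to finite order at $t_0$. By compactness, after shrinking $R_*$, $B$ and $U$, there is an $N$ such that
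\begin{equation} \max_{1 \leq |\nu| \leq N} |\partial_t^\nu G| \geq c \qquad (x \in B, \ t \in U, \ 0 < R \leq R_*, \ \tfrac12 \leq |w| \leq 1). \label{finitetype} \end{equation}

\begin{lemma}\label{coercive}
There is a $C_0$ with the following property. Let $x \in B$, $0 < \theta \leq 1/2$ and $|\det A| = 1$, and suppose $\|\tilde\pi_t - \pi_t\| \leq \theta^{C_0}$ for $t \in U$. Then
\begin{align}
|\{ t \in U : J(\tilde\pi_t A) < \theta^{C_0} \|A\|^{1/n} \}| & \leq \theta, \label{coer1} \\
|\{ t \in U : J(\tilde\pi_t A) \leq \lambda \}| & \leq \theta + C\lambda^{1/a} \quad \text{for all } \lambda > 0. \label{coer2}
\end{align}
\end{lemma}
\begin{proof}
One may assume that $A$ is positive definite, with eigenvalues $a_1 \geq \cdots \geq a_n$. Let $V_j$ be the span of the first $j$ eigenvectors. Take $\delta := \theta^C$ with $C$ large. By \eqref{svest}, outside a set of measure $\theta$ one has $\sv_{i_j}(\pi_t|_{V_j}) \geq 2\delta$ for all $0<j<n$. For such $t$, $\sv_{i_j}(\tilde\pi_t A) \geq \delta a_j$, provided $C_0 \geq C$.

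Put $i_0 := 0$ and $i_n := n-k$. Then $i_j - i_{j-1} \in \{0,1\}$, $i_{n-1} = i_n$, and $i_j - j(n-k)/n \geq 1/n$ for $0<j<n$. Since $\prod_j a_j = 1$, summation by parts gives
\[ J(\tilde\pi_t A) \geq \delta^{n-k} \prod_{j=1}^n a_j^{i_j - i_{j-1}} = \delta^{n-k} \prod_{j=1}^{n-1} \Big(\frac{a_j}{a_{j+1}}\Big)^{i_j - \frac{j(n-k)}{n}} \geq \delta^{n-k} \|A\|^{1/n}. \]
This proves \eqref{coer1} for large $C_0$. It also proves \eqref{coer2} when $\|A\| \geq \delta^{-n^2}$, the case $\lambda \geq 1$ being trivial.

Suppose instead that $\|A\| < \delta^{-n^2}$. The singular values of $\pi_t A$ are $\gtrsim \|A\|^{1-n}$, while $\|(\tilde\pi_t - \pi_t)A\| \leq \theta^{C_0}\|A\|$. For large $C_0$ it follows that $J(\tilde\pi_t A) \geq 2^{-n} J(\pi_t A)$, and \eqref{sublevel} gives \eqref{coer2}.
\end{proof}

\subsection{A convex potential and an estimate for cones}

Optimal transport was used in this way by Serre \cite{serre} for divergence-free tensors, and it underlies the recent endpoint curved Kakeya-Brascamp-Lieb inequalities of \cite{curved}. No novelty is claimed for the next lemma.

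\begin{lemma}\label{transport}
Let $X \subset \R^n$ be compact, with $|X| = h^n > 0$. There is a smooth convex function $\Psi$ on $\R^n$ such that $\det D^2\Psi \gtrsim h^{-n}$ on $X$ and
\begin{equation} \int \det\big(Dg^T \, D^2\Psi(g) \, Dg\big) \lesssim R^j \label{otbound} \end{equation}
for every $C^2$ map $g$ into $\R^n$, defined on a convex subset of $\R^j$ of diameter at most $10$, with $|Dg|, |D^2 g| \leq R$.
\end{lemma}
\begin{proof}
Take a strictly positive probability density $\psi$ with $\psi \geq h^{-n}/4$ near $X$. By the Brenier-McCann theorem \cite{mc95,mc97}, there is a convex $\Psi_1$ whose gradient transports $\psi$ to the uniform probability measure on the unit ball, and whose Alexandrov Hessian has determinant $\omega_n\psi$ almost everywhere. Let $\Psi$ be a mollification of $\Psi_1$ at a small scale. Then $|\nabla\Psi| \leq 1$. The distributional Hessian of $\Psi_1$ dominates the Alexandrov Hessian, so concavity of $\det^{1/n}$ gives the lower bound on $X$.

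Assume that $0$ is in the domain of $g$. The function $\Psi(g(w)) + R|w|^2/2$ has Hessian at least $Dg^T D^2\Psi(g) Dg$, and its gradient is $O(R)$. It is convex, so the integral of its Hessian determinant is the volume of its gradient image. This gives \eqref{otbound}.
\end{proof}

For $H > 0$ let $X_H := \{x \in X : D^2\Psi(x) \geq H^{-1} I\}$. By \eqref{otbound},
\begin{equation} \int_{g^{-1}(X_H)} \det(Dg^T Dg) \lesssim (RH)^j. \label{frostman} \end{equation}
The key point is that \eqref{frostman} holds for $j = k+1$ as well as for $j=k$. It can therefore be applied to the cones swept out by the submanifolds through one point.

\begin{lemma}\label{cone}
Let $X \subset B$ and $x \in B$, and write $y(t) := (t,\varphi(x,t))$. For every $R_0 \geq H$,
\[ \int_U \sigma^{y(t)}(\{ \tilde x \in X_H : |\tilde x - x| \geq R_0 \}) \, dt \lesssim H^k (H/R_0)^c. \]
\end{lemma}
\begin{proof}
For $0 < R \leq R_*$ put $\xi := H/R$, $g(t,w) := x + R(w, G(x,t,R,w))$, and
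\[ Z := \{ (t,w) : t \in U, \ \tfrac12 \leq |w| \leq 1, \ g(t,w) \in X_H \}. \]
It suffices to prove $|Z| \lesssim \xi^{k+c}$, since one may then multiply by $R^k$ and sum over dyadic $R \gtrsim R_0$. One may assume that $\xi$ is small. The first and second derivatives of $g$ are $O(R)$. Two estimates are needed. In each, all coordinates of $t$ other than one, $t_i$, are frozen and are integrated at the end.

As a map of $(t_i,w)$, $g$ satisfies $\det(Dg^T Dg) \geq R^{2k+2}|\partial_{t_i} G|^2$. So \eqref{frostman} gives
\begin{equation} |Z \cap \{|\partial_{t_i} G| \geq \delta\}| \lesssim \delta^{-2}\xi^{k+1}. \label{cone1} \end{equation}

Next, let $P$ be a component of a $t$-derivative of $G$ of order at most $N$. The second estimate is that, for some $C_* \geq 2$ and all small $\kappa$ and $\delta \leq \kappa^3$,
\begin{equation} |Z \cap \{ |P| \leq \delta, \ |\partial_{t_i} P| \geq \kappa \}| \lesssim \delta\kappa^{-C_*}\xi^k. \label{cone2} \end{equation}
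To see this, cover the set by $O(\kappa^{-2k-1})$ boxes centered at points of it, of length $c\kappa$ in $t_i$ and $c^2\kappa^2$ in $w$. If $c$ is small, then $|\partial_{t_i} P| \geq \kappa/2$ on each box, and each level set $\{P = v\}$ with $|v| \leq \delta$ is a graph $t_i = \tau_v(w)$ over the whole base of the box. The first and second derivatives of $\tau_v$ are $O(\kappa^{-3})$. The map $w \mapsto g(\tau_v(w),w)$ has Gram determinant at least $R^{2k}$, because its first $k$ coordinates are $x' + Rw$. By \eqref{frostman}, the preimage of $X_H$ under this map has measure $O(\kappa^{-3k}\xi^k)$. Integrating in $v$, with $dt_i \leq 2\kappa^{-1} dv$, gives \eqref{cone2}.

Now let $\delta_1 := \xi^{1/4}$ and $\delta_{l+1} := \delta_l^{1/(2C_*)}$. By \eqref{finitetype}, at each point of $Z$ there is a least $l \in \{1,\ldots,N\}$ such that some component of a $t$-derivative of $G$ of order $l$ has absolute value at least $\delta_l$. The points with $l = 1$ have measure $O(\xi^{k+1/2})$ by \eqref{cone1}. Those with a given $l > 1$ have measure $O(\delta_{l-1}^{1/2}\xi^k)$, by \eqref{cone2} with $\delta = \delta_{l-1}$ and $\kappa = \delta_l$.
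\end{proof}

\subsection{Polynomial approximation on a cube}

Put $r_0 := 1+a$ and $q_0 := r_0 n/(n-k)$. The next lemma combines smoothing with polynomial approximation, as was done in \cite{g3}. Its uniformity in the size of the cube is what matters here.

\begin{lemma}\label{local}
Let $X$ be a Borel subset of a cube of side $R$ in $B$. For all Borel sets $E$, all $\epsilon > 0$ and all $0<\theta \leq 1/2$,
\[ \int_X T\chi_E \leq C_\epsilon \theta^{-\epsilon} |E|^{1/r_0}|X|^{1/q_0'} + C\theta|X| + C\theta^c R^{k/2} (|E||X|)^{1/2}. \]
\end{lemma}
\begin{proof}
Let $x_*$ be the center of the cube. Substitute $x_* + Rx$ for $x$ and $\varphi(x_*,t) + Ru$ for $u$. This replaces $\varphi$ by $R^{-1}(\varphi(x_*+Rx,t) - \varphi(x_*,t))$, which has uniformly bounded derivatives and the same matrices $\pi_t$. It multiplies $|X|$ and $\int_X T\chi_E$ by $R^{-n}$, and $|E|$ by $R^{k-n}$. So it suffices to treat the rescaled function on the unit cube, with $R=1$.

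Fix an integer $D \geq nC_0/\epsilon$ and put $\delta := c_D\theta^{C_0}$, with $c_D$ small. Let $\eta$ be a Schwartz function on $\R^{n-k}$ whose Fourier transform has compact support and equals $1$ near $0$. Subscripts denote $L^1$-normalized dilates, and convolutions act in $u$. By Lemma \ref{smoothing} in the Appendix, $\|T(\chi_E - \chi_E * \eta_\delta)\|_2 \lesssim \delta^c|E|^{1/2}$. This accounts for the last term.

Let $\eta^*$ be the probability density proportional to $(1+|u|)^{-n}$, and let $f := \chi_E * \eta^*_\delta$. Then $|\chi_E * \eta_\delta| \lesssim f \leq 1$ and $\int f = |E|$. Moreover $f(t,u) \approx f(t,\tilde u)$ when $|u - \tilde u| \leq \delta$.

Divide the unit cube into $O(\delta^{-n/D})$ cubes of side at most $\delta^{1/D}$. On each one, let $\tilde\varphi$ be the Taylor polynomial of $\varphi$ of degree $D$ in $x$. If $c_D$ is small, then $|\tilde\varphi - \varphi| \leq \delta$, the matrix $D_x\tilde\varphi$ has full rank, and $\|D_x\tilde\varphi - D_x\varphi\| \leq \theta^{C_0}$. By B\'ezout's theorem, the relation $u = \tilde\varphi(x,t)$ is left-algebraic of degree $D^{n-k}$. Let $\tilde T$ and $\tilde\Q$ be its operators, so that $Tf \lesssim \tilde T f$ on the small cube.

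Suppose $\mu := \tilde T f(x) \geq 4\theta$. By \eqref{coer2}, for each $A$ one has $J(D_x\tilde\varphi \, A) \gtrsim \mu^a$ outside a set of $t$ of measure $\mu/2$. Since $f \leq 1$, the remark following \eqref{jacobi} gives $\tilde\Q f(x) \gtrsim \mu^{1+a}$. Hence
\[ \tilde T f \lesssim \theta + (\tilde\Q f)^{1/r_0}. \]
By Theorem \ref{sharpthm}, $\|(\tilde\Q f)^{1/r_0}\|_{q_0} \leq C_D|E|^{1/r_0}$. Apply H\"older's inequality and sum over the small cubes, of which there are at most $C_\epsilon\theta^{-\epsilon}$.
\end{proof}

\subsection{Deduction of Theorem \ref{smooththm}}

Let $E$ be a Borel set of finite measure and let $X \subset B$ be compact. Put
\[ I := \int_X T\chi_E, \qquad \alpha := \frac{I}{|X|}, \qquad \beta := \frac{I}{|E|}, \qquad h := |X|^{1/n}, \]
and assume $I > 0$. The restricted weak type $(r,\frac{rn}{n-k})$ inequality is equivalent to $\beta \lesssim \alpha^{1-r}h^k$. By the Marcinkiewicz interpolation theorem, it suffices to show for each $\epsilon > 0$ that
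\begin{equation} \beta \leq C_\epsilon \alpha^{-a-\epsilon} h^k. \label{goal} \end{equation}
Since $\alpha \leq 1/2$, one may assume $\beta \geq h^k$, that is, $|E|h^k \leq I$. Large constants $C_1, C_2, C_3$ will be chosen in this order, independently of $\epsilon$.

\emph{Step 1: the potential is nearly isotropic.} Take $\Psi$ from Lemma \ref{transport}, and put $H := \alpha^{-C_1}h$. Apply \eqref{otbound} to the graph containing $\ri{y} \cap B$, integrate over $y \in E$, and use \eqref{fubini}. This gives
\begin{equation} \int_X \int_U \chi_E(t,\varphi(x,t)) \det\big(D^2\Psi(x)|_{\ker\pi_t}\big) \, dt \, dx \lesssim |E|. \label{otkakeya} \end{equation}
Let $x \in X \setminus X_H$, and let $A$ correspond to $M = D^2\Psi(x)$ as in \eqref{jacobi}. Then $\|A\|^2 \gtrsim \alpha^{-C_1}$. Apply \eqref{coer1} with $\theta = \alpha/4$. Outside a set of $t$ of measure $\alpha/4$, it gives
\[ \det\big(D^2\Psi(x)|_{\ker\pi_t}\big) \gtrsim h^{-k} J(\pi_t A)^2 \gtrsim h^{-k}\alpha^{2C_0 - C_1/n}. \]
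Therefore, if $C_1$ is large,
\[ \int_{X \setminus X_H} T\chi_E \leq \frac{\alpha|X|}{4} + C\alpha^{C_1/n - 2C_0}|E|h^k \leq \frac I2. \]
With $b(y) := \sigma^y(X_H)$, this says that $\int_E b \geq I/2$.

\emph{Step 2: localization.} Put $R_0 := \alpha^{-C_2}H$. Discard the points $y \in E$ with $b(y) < \beta/4$, which contribute at most $I/4$ to $\int_E b$. Let $E_*$ be the set of remaining $y$ such that no ball of radius $R_0$ carries half of the measure $\sigma^y|_{X_H}$. By \eqref{fubini} and Lemma \ref{cone},
\[ \frac\beta8 \int_{E_*} b \leq \int \! \int_{X_H} \sigma^y(\{\tilde x \in X_H : |\tilde x - x| \geq R_0\}) \, d\sigma^y(x) \, dy \lesssim |X| H^k \alpha^{cC_2}. \]
Since $\beta \geq h^k$, it follows that $\int_{E_*} b \leq C \alpha^{cC_2 - kC_1}|X| \leq I/8$ if $C_2$ is large. Discard $E_*$ as well.

Partition $B$ into congruent cubes $Q$ of side $R \approx \min(R_0,1)$. For each surviving $y$, some cube satisfies $\sigma^y(X_H \cap Q) \gtrsim b(y)$. Assign $y$ to the first such cube. This gives pairwise disjoint sets $E_Q \subset E$ with
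\[ I \lesssim \sum_Q \int_{X \cap Q} T\chi_{E_Q}. \]

\emph{Step 3: summation.} Apply Lemma \ref{local} to each term, with $\theta := \alpha^{C_3}$. Since $1/r_0 + 1/q_0' \geq 1$, H\"older's inequality gives
\[ I \lesssim C_\epsilon\alpha^{-C_3\epsilon}|E|^{1/r_0}|X|^{1/q_0'} + \alpha^{C_3}|X| + \alpha^{cC_3}R_0^{k/2}(|E||X|)^{1/2}. \]
Here $|X| = I/\alpha$ and $R_0^k|E| \leq \alpha^{-k(C_1+C_2)} I$. If $C_3$ is large, the last two terms can be absorbed into the left-hand side. Raising the remaining inequality to the power $r_0$ gives $\beta \leq C_\epsilon \alpha^{-a - r_0C_3\epsilon}h^k$. Since $\epsilon$ is arbitrary, \eqref{goal} follows. \qed

\medskip
Simplicity was not used in \eqref{otkakeya}. On its own, that inequality combines with \eqref{jacobi} and \eqref{sublevel} to give $\beta \lesssim \alpha^{-2a}h^k$. This yields the range $r > 1+2a$ mentioned in the introduction.

\section{Failure at the endpoint: Proof of Theorem \ref{counterthm}}
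\label{countersec}

The construction uses the instability of sublevel exponents in three variables, a phenomenon discovered by Varchenko \cite{var}. The derivative of the defining function travels many times around a loop of polynomials. Each polynomial on the loop obeys the required sublevel estimate, but their average does not.

For $\epsilon \geq 0$, $\theta \in \R$ and $t \in \R^3$, put
\[ P_{\epsilon,\theta}(t) := z^6 + \epsilon^2 z^4\cos\theta + \epsilon^3 z^3\sin\theta, \qquad z := |t|^2 - \epsilon. \]

\begin{proposition}\label{loop}
Uniformly in $\epsilon$, $\theta$, $v \in \R$ and $\lambda \geq 0$,
\[ |\{ t \in \R^3 : |P_{\epsilon,\theta}(t) - v| \leq \lambda \}| \lesssim \lambda^{1/4}. \]
\end{proposition}
\begin{proof}
Since $P_{\epsilon,\theta}(\epsilon^{1/2}t) = \epsilon^6 P_{1,\theta}(t)$, scaling reduces matters to $\epsilon \in \{0,1\}$. If $\epsilon = 0$, or if $\epsilon = 1$ and $|t|$ is large, then $P_{\epsilon,\theta}$ is a bi-Lipschitz function of $|t|^{12}$. On the sublevel set, $|t|^3$ is then confined to an interval of length $O(\lambda^{1/4})$, which suffices.

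For $\epsilon = 1$, the $z$-derivative of $P_{1,\theta}$ is $z^2(6z^3 + 4z\cos\theta + 3\sin\theta)$, which has no zero of order greater than $3$. So, for bounded $z$, one of the first four $z$-derivatives is bounded below at each point, uniformly in $\theta$. Van der Corput's sublevel estimate finishes the proof.
\end{proof}

Fix $\chi \in C_c^\infty((1,2))$ with $0 \leq \chi \leq 1$ and $\chi = 1$ on $[5/4,7/4]$. On the interval $2^{-j}(1,2)$, $j \geq 1$, put $\epsilon(x_1) := e^{-j^2}\chi(2^j x_1)$ and $\theta(x_1) := 4^j x_1$. Put both equal to zero elsewhere. The functions $\epsilon$, $\epsilon^2\cos\theta$ and $\epsilon^3\sin\theta$ are $C^\infty$ on $\R$. For $x \in \R^2$ and $y = (t,u) \in \R^3 \times \R$, define
\[ \varphi(x_1,t) := \int_0^{x_1} P_{\epsilon(b),\theta(b)}(t) \, db, \qquad \rho(x,y) := x_2 + \varphi(x_1,t) - u. \]
Here $d\sigma = dt$. With $m = 2$ one has $p = 1$, and $\blw$ is the absolute value of the determinant formed by stacking the two matrices. It equals $|P_{\epsilon,\theta}(t) - P_{\epsilon,\theta}(\tilde t)|$. Fixing one point of $F$ and applying Proposition \ref{loop} gives \eqref{noncon} with $s=4$.

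Fix a large $j$, and write $\epsilon := e^{-j^2}$ and $\nu := 4^j$. The interval $2^{-j}(5/4,7/4)$ contains $N \approx 2^j$ points $b_1,\ldots,b_N$ of $(2\pi/\nu)\mathbb Z$. On this interval,
\[ \varphi(x_1,t) - \varphi(b_1,t) = (x_1 - b_1)z^6 + \frac{\epsilon^2 z^4\sin\nu x_1}{\nu} + \frac{\epsilon^3 z^3(1-\cos\nu x_1)}{\nu}. \]
Let $h > 0$ be sufficiently small depending on $j$, and put $L := h/(\epsilon\nu)$ and $w := \epsilon^2 L h^4$. If $|z| \leq h$ and $|x_1 - b_i| \leq L$ for some $i$, the three terms are bounded by $w/2$, $w$ and $w/2$ respectively. Define
\[ E := \{ |z| \leq h, \ |u - \varphi(b_1,t)| \leq 3w \}, \qquad X := \bigcup_{i=1}^N \{ |x_1 - b_i| \leq L, \ |x_2| \leq w \}. \]
Let $\alpha := |\{t : |z| \leq h\}| \approx \epsilon^{1/2}h$. Then $T\chi_E \geq \alpha$ on $X$, while $|E| \approx \alpha w$ and $|X| \approx NLw$. Hence
\[ \frac{\alpha^6|X|}{|E|^2} \approx \frac{N\alpha^4 L}{w} \approx N \longrightarrow \infty \quad \text{as } j \to \infty. \]
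The sets $E$ and $X$ shrink to the origin, so restricted weak type $(3,6)$ fails on every neighborhood of it.

For the second example, adjoin variables $(\xi,\zeta) \in \R^3 \times \R^3$ to $x$ and $(\tau,v) \in (-1,1) \times \R^3$ to $y$, and adjoin the three components $\zeta + \tau\xi - v$ to $\rho$. Now $n = n' = 8$, $k = 4$, $d\sigma = dt\,d\tau$, and
\[ \blw = |P_{\epsilon,\theta}(t) - P_{\epsilon,\theta}(\tilde t)| \, |\tau - \tilde\tau|^3. \]
If $\blw \leq \lambda$ on $F \times F$, fix a point $(\tilde t,\tilde\tau)$ of $F$. Proposition \ref{loop} gives
\[ \sigma(F) \lesssim \lambda^{1/4}\int_{-1}^1 |\tau - \tilde\tau|^{-3/4} d\tau \lesssim \lambda^{1/4}, \]
so \eqref{noncon} again holds with $s=4$. Multiply $E$ by $\{|\tau| < c, \ |v| < 2c\}$ and $X$ by $\{|\xi|, |\zeta| < c\}$, where $c$ is small and fixed. This changes the ratio above by a fixed factor, and the proof is complete. \qed

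\section{Appendix}
\label{appendix}

The following estimate was used in Lemma \ref{local}. It is a variable-coefficient version of the velocity averaging argument of \cite{glps}. A proof is included because the bound must be uniform over the rescaled functions $\varphi$.

\begin{lemma}\label{smoothing}
In the setting of the proof of Lemma \ref{local}, with $x$ ranging over the unit cube, $\|T(f - f*\eta_\delta)\|_2 \lesssim \delta^c\|f\|_2$ for all small $\delta$.
\end{lemma}
\begin{proof}
Since $B$ and $U$ are small, $\partial\varphi/\partial x''$ is close to a fixed invertible matrix. Therefore
\begin{equation} \int g(\varphi(x,t)) \, dx \lesssim \int g(u) \, du \quad \text{for all } g \geq 0. \label{submersion} \end{equation}
Decompose $f - f*\eta_\delta$ into Littlewood-Paley pieces $f_\lambda$ in $u$, with dyadic $\lambda \gtrsim 1/\delta$. It suffices to prove $\|Tf_\lambda\|_2 \lesssim \lambda^{-c}\|f\|_2$.

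Divide the unit cube into cubes $Q$ with centers $x_Q$ and side $\varrho \approx \lambda^{-2/3}$. Let $\varphi_Q$ be the first-order Taylor polynomial of $\varphi$ in $x$ at $x_Q$. With $\mathcal M$ the Hardy-Littlewood maximal operator in $u$, one has on $Q$ that
\[ |f_\lambda(t,\varphi) - f_\lambda(t,\varphi_Q)| \lesssim \lambda\varrho^2 \mathcal M f(t,\varphi). \]
By \eqref{submersion}, the total error from this replacement is $O(\lambda^{-1/3}\|f\|_2)$ in $L^2$.

Take a Schwartz function with compactly supported Fourier transform and modulus at least $1$ on the unit cube, and let $w_Q$ be its rescaling to $Q$. Put $g_{Q,t}(x) := w_Q(x) f_\lambda(t,\varphi_Q(x,t))$. Any $\xi$ in the Fourier support of $g_{Q,t}$ lies within $O(\lambda^{2/3})$ of $\pi_t^T\zeta$ for some $|\zeta| \approx \lambda$, where $\pi_t = D_x\varphi(x_Q,t)$. This forces $\xi \neq 0$ and $\sv_{n-k}(\pi_t|_{\xi^\perp}) \lesssim \lambda^{-1/3}$. Since $i_{n-1} = n-k$, \eqref{svest} shows that for each $\xi$ this happens on a set of $t$ of measure $O(\lambda^{-c})$. By Plancherel's theorem and the Cauchy-Schwarz inequality,
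\begin{align*} \Big\| \int_U g_{Q,t} \, dt \Big\|_2^2 & \lesssim \lambda^{-c}\int_U \|g_{Q,t}\|_2^2 \, dt \\
& \lesssim \lambda^{-c} \int_U \! \int |f_\lambda(t,u)|^2 \, \varrho^k \Big(1 + \frac{|u - \varphi(x_Q,t)|}{\varrho}\Big)^{-n} du \, dt. \end{align*}
By \eqref{submersion}, the weights in the last integral have bounded sum over $Q$. Summing over $Q$ proves the lemma.
\end{proof}

\end{document}
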